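\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Metric Dorronsoro estimates]{Dorronsoro estimates for maps \\ into metric spaces}
\author{Claude}
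\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dorronsoro's theorem says that the errors made in approximating a Lipschitz function on $\R^n$ by affine functions are square summable over locations and scales. This paper extends the theorem, with the same sharp range of integrability exponents, to Lipschitz maps from $\R^n$ into an arbitrary metric space. Seminorms take the place of affine functions, as in Kirchheim's differentiation theorem. The best earlier result in this generality was a weak Carleson condition, due to Azzam and Schul.

As an application, I characterise uniformly rectifiable metric spaces by the square summability of a bilateral flatness coefficient. A condition of this kind was asked for by Bate, Hyde and Schul.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an $L$-Lipschitz function $f \colon \R^n \to \R$, and measure its distance from the affine functions $A$ on a cube $Q$ by
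\[ \beta_p(Q) := \inf_A \frac{1}{\diam(Q)} \left( \fint_Q |f - A|^p \right)^{1/p}. \]
Call an exponent $p \geq 1$ \emph{admissible} if $p < 2n/(n-2)$ for $n \geq 3$, if $p < \infty$ for $n = 2$, and if $p \leq \infty$ for $n = 1$. Dorronsoro's theorem \cite{Do}, in the form studied by Orponen \cite{Or}, states that
\begin{equation}\label{classical} \sum_{Q \in \calD,\, Q \subset Q_0} \beta_p(CQ)^2 |Q| \lesssim_{n,p,C} L^2|Q_0|, \qquad Q_0 \in \calD, \end{equation}
for admissible $p$ and all $C \geq 1$. Here $\calD$ denotes the dyadic cubes, and $CQ$ is the dilation of $Q$ by $C$ about its centre $x_Q$.

Suppose now that $f$ takes values in a metric space $(X,d)$. Affine maps are no longer available. However, Kirchheim \cite{Ki} proved that near almost every point, $d(f(x),f(y))$ agrees to first order with $N(x-y)$ for some seminorm $N$. This suggests the coefficients
\[ \md_{p,q}(Q) := \inf_N \frac{1}{\diam(Q)} \left( \fint_Q \left( \fint_Q |d(f(x),f(y)) - N(x-y)|^q \, dy \right)^{p/q} dx \right)^{1/p}, \]
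where $N$ ranges over the seminorms on $\R^n$, and infinite exponents stand for suprema. The main result is that \eqref{classical} survives with no assumptions on $X$.

\begin{thm}\label{main} Let $X$ be a metric space, and let $f \colon \R^n \to X$ be $L$-Lipschitz. Assume that either
\begin{itemize}
\item[\textup{(a)}] $p$ is admissible and $q = 1$, or
\item[\textup{(b)}] $p = q = 2$.
\end{itemize}
Then, for every $C \geq 1$,
\[ \sum_{Q \in \calD,\, Q \subset Q_0} \md_{p,q}(CQ)^2 |Q| \lesssim_{n,p,C} L^2 |Q_0|, \qquad Q_0 \in \calD. \]
\end{thm}

The case $X = \R$ of (a) gives back \eqref{classical} for every admissible $p$, see Proposition \ref{scalar}. The range of $p$ in (a) is optimal, see Example \ref{endpoint}. The use of two exponents is necessary: for $n \geq 3$, the estimate fails for $\md_{p,p}$ as soon as $p > 2(n-1)/(n-2)$, which is strictly inside the admissible range, see Example \ref{diagonal}. Apart from that example, I do not know for which $p > 2$ the estimate holds for $\md_{p,p}$.

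\subsection{Existing results}
Dorronsoro's theorem has been extended to other domains, including Heisenberg groups \cite{FO}, uniformly rectifiable sets \cite{AMV}, and, recently, RCD spaces \cite{Hy}. On the side of the target, Hyt\"onen and Naor \cite{HN} treated uniformly convex Banach spaces, with the square replaced by a power depending on the space. Some such hypothesis is needed for affine approximation, since a Lipschitz curve in $L^1$ can be nowhere differentiable.

For general targets, the closest earlier result is due to Azzam and Schul \cite{AS}. They proved that the cubes $Q \subset Q_0$ with $\md_{\infty,\infty}(3Q) > \delta L$ have total volume at most $C_{\delta,n}|Q_0|$, with an unspecified constant $C_{\delta,n}$. This counts the bad cubes, but it does not sum any power of the coefficients. Theorem \ref{main} implies the result of \cite{AS} with $C_{\delta,n} \lesssim_n \delta^{-2n-2}$, see Corollary \ref{sup}.

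\subsection{The proof strategy}
Like the argument in \cite{Or}, the proof starts from information along lines. In a metric space, this information is that the excess in the triangle inequality is summable over scales. That fact was used by Schul \cite{Sc} and in \cite{AS}. The difficulty is to compare different lines without losing the exponent $2$. In \cite{Or} this is done by interpolating an affine map at the corners of a simplex, but a seminorm is not determined by finitely many values.

I use the Fourier transform instead. The difference quotients of $f$ in a direction $v$ behave like a bounded submartingale, and the sequence of its increments turns out to be $\tfrac12$-H\"older in $v$. This regularity is traded for almost half a derivative in $x$. The idea of such a trade comes from the averaging lemmas of kinetic theory \cite{GLPS,Bo}. The resulting estimate, Proposition \ref{high}, takes a supremum along each line and an $L^2$ average over lines, as do the numbers $\beta^1_{\infty,2}$ in \cite{Or}. Averaging over the lines through a point gains another half of a derivative, and this produces the exponent $2n/(n-2)$. Finally, the seminorm is found by taking a convex hull, as in \cite{AS}.

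\subsection{A square function for uniformly rectifiable metric spaces}
Bate, Hyde and Schul \cite{BHS} extended several of David and Semmes' characterisations of uniform rectifiability \cite{DS} to metric spaces. They left open the problem of adding a square summability condition to their list, and pointed to a generalisation of \cite{AS} as the first step. Theorem \ref{UR} below provides such a condition. The coefficients are a bilateral variant of the $\iota$-numbers of F\"assler and Violo \cite{FV}, and they are defined in Section \ref{metricSection}.

\section{Proofs in Euclidean space}

Fix $f$, $C$, $Q_0$, $p$ and $q$ as in Theorem \ref{main}. Implicit constants may depend on $n$, $p$, $C$, and on a parameter $0 < \sigma < \tfrac12$ chosen at the end. Let $B$ be the closed unit ball of $\R^n$.

After scaling and translating, one may assume that $L = 1$, $x_{Q_0} = 0$ and $\diam(CQ_0) = 1$. Let $\calD_k$, $k \geq 0$, consist of the descendants of $Q_0$ of generation $k$. Thus $\diam(CQ) = 2^{-k}$ for $Q \in \calD_k$, and $CQ \subset B$. Precompose $f$ with the $1$-Lipschitz map which is the identity on $B$ and equals $(2-|x|)_+x/|x|$ elsewhere. This does not change the coefficients, and it makes $f$ constant outside $2B$. Write
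\[ \rho(x,y) := d(f(x),f(y)). \]

\subsection{Frequency decompositions}
Fix a smooth even function $0 \leq \varphi \leq 1$ which equals $1$ on $\tfrac12 B$ and is supported in $B$. Let $P_k$ be the Fourier multiplier with symbol $\varphi(2^{-k}\xi)$, and let $\Delta_k := P_{k+1} - P_k$. Note that $P_kP_m = P_k$ for $m > k$. Set $w_k(x) := 2^{kn}(1 + 2^k|x|)^{-n-1}$. If $u \in L^2$ has Fourier support in $2^{k+1}B$, then $u = P_{k+2}u$, so Cauchy--Schwarz gives
\begin{equation}\label{bern} |u|^2 \lesssim w_k * |u|^2. \end{equation}
Since $w_k$ is roughly constant on sets of diameter $2^{-k}$, one also has
\begin{equation}\label{sample} \sum_{Q \in \calD_k} |Q| \sup_{CQ} \, (w_k * |u|) \lesssim \|u\|_1, \qquad u \in L^1. \end{equation}

\subsection{Difference quotients and their excess}
For $k \geq -1$ and $v \in 2B$, let
\[ g_k^v(x) := 2^k \rho(x, x + 2^{-k}v). \]
This function is supported in $6B$, is $2^{k+1}$-Lipschitz, and satisfies
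\[ 0 \leq g_k^v \leq |v|, \qquad |g_k^v - g_k^{v'}| \leq |v - v'|. \]
The superscript $v$ will often be omitted. For integers $k \leq m$, define
\[ S_k^v u(x) := \int_0^1 u(x + t2^{-k}v) \, dt, \qquad T^v_{k,m}u(x) := 2^{k-m} \sum_{0 \leq i < 2^{m-k}} u(x + i2^{-m}v). \]
Then $S_k = T_{k,m}S_m$. The symbol of $S_k^v$ is $s(2^{-k}\xi \cdot v)$, where $s(t) := (e^{it}-1)/(it)$.

The \emph{excess} is the function $E_{k,m} := T_{k,m}g_m - g_k$. With $x_i := x + i2^{-m}v$ and $I := 2^{m-k}$, it reads
\[ E_{k,m}(x) = 2^k \Big[ \sum_{0 \leq i < I} \rho(x_i,x_{i+1}) - \rho(x_0,x_I) \Big] \geq 0. \]
Therefore $\|E_{k,m}\|_1 = \int g_m - \int g_k$, and a telescoping sum gives
\begin{equation}\label{excess} \sum_{k \geq -1} \|E^v_{k,k+j}\|_1 \lesssim j, \qquad j \geq 1, \ v \in 2B. \end{equation}
By the triangle inequality, the bracket formed with the chain $x_i,\ldots,x_{i+I}$ is at most the one formed with $x_0,\ldots,x_{2I}$. In other words, for $k \geq 0$,
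\begin{equation}\label{monotone} E_{k,m}(x + i2^{-m}v) \leq 2E_{k-1,m}(x), \qquad 0 \leq i \leq 2^{m-k}. \end{equation}

The operators $T_{k,m}$ depend on $v$, and the next definition removes this inconvenience. Since $s$ has no zeros on $[-2,2]$, one can define a multiplier $R_k^v$ with symbol $\varphi(2^{-k}\xi)/s(2^{-k}\xi \cdot v)$. Its kernel is real. Both the kernel and its $v$-gradient are $O(w_k)$. Set
\[ G_k^v := R_k^v g_k^v \quad \text{and} \quad D_k^v := G^v_{k+1} - P_kG^v_{k+1}, \qquad k \geq 0. \]
Then
\begin{equation}\label{Gbounds} \|G_k^v\|_1 + \|G_k^v\|_\infty \lesssim 1, \qquad \|G_k^v - G_k^{v'}\|_\infty \lesssim |v - v'|. \end{equation}
Comparing symbols, one finds that $R_kT_{k,m} = P_kR_m$ for $m > k$. Hence
\begin{equation}\label{recursion} P_kG_m - G_k = R_kE_{k,m}, \qquad m > k \geq 0. \end{equation}
Also $S_{m+1}D_m = \Delta_m g_{m+1}$, and applying $T_{k,m+1}$ to this identity gives
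\begin{equation}\label{split} \Delta_m g_k = S_kD_m - \Delta_m E_{k,m+1}, \qquad m \geq k \geq 0. \end{equation}

\subsection{Estimates for the high frequencies}
According to \eqref{excess} and \eqref{recursion}, the functions $G_k$ resemble a martingale, up to errors summable in $L^1$. The usual orthogonality argument then controls the increments $D_k$.

\begin{lemma}\label{energy} For $v,v' \in 2B$,
\[ \sum_{m \geq 0} \|D_m^v - D_m^{v'}\|_2^2 \lesssim |v - v'| \quad \text{and} \quad \sum_{m \geq 0} \|D_m^v\|_2^2 \lesssim 1. \]
\end{lemma}

\begin{proof} Let $U_m := G_m^v - G_m^{v'}$. Since $(1-\varphi)^2 \leq 1 - \varphi^2$, Plancherel's theorem gives
\[ \|D_m^v - D_m^{v'}\|_2^2 \leq \|U_{m+1}\|_2^2 - \|P_mU_{m+1}\|_2^2. \]
By \eqref{Gbounds} and \eqref{recursion},
\begin{align*} \|U_m\|_2^2 - \|P_mU_{m+1}\|_2^2 & \leq \|U_m + P_mU_{m+1}\|_\infty \|U_m - P_mU_{m+1}\|_1 \\
& \lesssim |v - v'| \big( \|E^v_{m,m+1}\|_1 + \|E^{v'}_{m,m+1}\|_1 \big). \end{align*}
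Combine these estimates and sum over $m$. The differences $\|U_{m+1}\|_2^2 - \|U_m\|_2^2$ telescope, and $\|U_m\|_2^2 \lesssim |v - v'|$ by \eqref{Gbounds}. The remaining terms are handled by \eqref{excess}. This proves the first claim. The second one is the case $v' = 0$, because $D_m^0 = 0$. \end{proof}

The next lemma converts the regularity in $v$ into cancellation along long segments.

\begin{lemma}\label{averaging} For every $j \in \Z$,
\[ \sum_{m \geq 0} \int_B \|S^v_{m-j}D_m^v\|_2^2 \, dv \lesssim 2^{-2\sigma j}. \]
\end{lemma}

\begin{proof} Let $u_{m,\xi}(v) := \varphi(v/2)\widehat{D_m^v}(\xi)$, extended by zero outside $2B$. By Lemma \ref{energy},
\[ \sum_m \int |u_{m,\xi}(v) - u_{m,\xi}(v')|^2 \, d\xi \lesssim \min\{1,|v - v'|\}, \]
and the left hand side vanishes unless $v$ or $v'$ lies in $2B$. Since $0 < 2\sigma < 1$, this can be integrated against $|v - v'|^{-n-2\sigma} \, dv \, dv'$. The result is a bound in the fractional Sobolev space $H^\sigma$:
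\begin{equation}\label{sobolev} \sum_m \int \|u_{m,\xi}\|_{H^\sigma(\R^n)}^2 \, d\xi \lesssim 1. \end{equation}
The function $u = u_{m,\xi}$ vanishes unless $|\xi| \sim 2^m$. Fix such a $\xi$, and a line $\ell$ parallel to it. Since $s \in L^{1/\sigma}(\R)$, the function $v \mapsto s(2^{j-m}\xi \cdot v)$ has norm $\lesssim 2^{-\sigma j}$ in $L^{1/\sigma}(\ell)$. H\"older's inequality and the embedding $H^\sigma(\R) \subset L^{2/(1-2\sigma)}(\R)$ now give
\[ \int_\ell |s(2^{j-m}\xi \cdot v)u(v)|^2 \lesssim 2^{-2\sigma j}\|u\|_{H^\sigma(\ell)}^2. \]
By Plancherel's theorem, the integral of $\|u\|^2_{H^\sigma(\ell)}$ over all lines parallel to $\xi$ is $\lesssim \|u\|_{H^\sigma(\R^n)}^2$. It remains to integrate in $\xi$, sum in $m$, and use \eqref{sobolev}. \end{proof}

Define a maximal operator along segments by
\[ M_k^v u(x) := \sup_{0 \leq t \leq 1} |u(x + t2^{-k}v)|. \]

\begin{proposition}\label{high} For every $j \geq 0$,
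\[ \sum_{k \geq 0} \int_B \|M_k^v \Delta_{k+j} g_k^v\|_2^2 \, dv \lesssim 2^{-2\sigma j}. \]
\end{proposition}

\begin{proof} Write $m = k + j$, and consider the two terms in \eqref{split}.

The first one is treated by the Rademacher--Menshov device. For $0 \leq t \leq 1$, the interval $[t,t+1]$ is, up to a null set, a disjoint union of dyadic subintervals of $[0,2]$, with at most two of each length $2^{-i}$, $i \geq 0$. The integral of $t \mapsto u(x + t2^{-k}v)$ over such a subinterval is, as a function of $x$, a translate of $2^{-i}S_{k+i}u$. Bounding the maximum over the $2^{i+1}$ subintervals by their $\ell^2$ sum, one obtains
\[ \|M_kS_ku\|_2 \lesssim \sum_{i \geq 0} 2^{-i/2}\|S_{k+i}u\|_2. \]
Lemma \ref{averaging}, applied with $j - i$ in place of $j$, therefore gives
\begin{equation}\label{first} \Big( \sum_{k \geq 0} \int_B \|M_kS_kD_{k+j}\|_2^2 \, dv \Big)^{1/2} \lesssim \sum_{i \geq 0} 2^{-i/2}2^{-\sigma(j-i)} \lesssim 2^{-\sigma j}. \end{equation}

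For the second term, write $t2^{-k}v = i2^{-m-1}v + a$ with $0 \leq i \leq 2^{j+1}$ and $|a| \leq 2^{-m}$. The kernel of $\Delta_m$ is still $O(w_m)$ after a translation by $a$. So \eqref{monotone} implies
\[ M_k\Delta_mE_{k,m+1} \lesssim w_m * E_{k-1,m+1}. \]

Finally, $\|\Delta_m g_k\|_\infty \lesssim 2^{-j}$, because $g_k$ is $2^{k+1}$-Lipschitz. Thus
\[ M_k\Delta_mg_k \lesssim M_kS_kD_m + \min\{2^{-j}, w_m * E_{k-1,m+1}\}. \]
The square of the last term is at most $2^{-j} w_m * E_{k-1,m+1}$. By \eqref{excess}, its total contribution is $\lesssim (j+2)2^{-j} \lesssim 2^{-2\sigma j}$. Together with \eqref{first}, this proves the proposition. \end{proof}

\subsection{Estimates for the low frequencies}
Fix a Schwartz function $\eta \geq 0$ with integral $1$ and Fourier support in $\tfrac12 B$, and let $\eta_k(x) := 2^{kn}\eta(2^kx)$. For $Q \in \calD_k$ and $v \in B$, set
\[ c_Q(v) := (\eta_k * G_k^v)(x_Q). \]
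By \eqref{Gbounds}, the functions $c_Q$ are uniformly bounded and uniformly Lipschitz on $B$. I first show that $P_kg_k^v$ is close to $c_Q(v)$ on $CQ$, and then that $c_Q$ is close to a seminorm.

\begin{lemma}\label{low} For every $v \in B$,
\[ \sum_{k \geq 0} \sum_{Q \in \calD_k} |Q| \sup_{CQ} |P_kg_k^v - c_Q(v)|^2 \lesssim 1. \]
\end{lemma}

\begin{proof} Let $W_k$ be the multiplier with symbol $\exp(-|2^{-k}\xi|^2)$. Its kernel is positive, and $0 \leq g_{k-1} \leq T_{k-1,k}g_k$, so $\|W_{k-1}g_{k-1}\|_2 \leq \|W_{k-1}g_k\|_2$. Since $e^{-2t^2} - e^{-8t^2} \gtrsim t^2$ on $[0,1]$, it follows that
\begin{align} \sum_{k \geq 0} \int_{2^kB} |2^{-k}\xi|^2|\widehat{g_k}(\xi)|^2 \, d\xi & \lesssim \sum_{k \geq 0} \big( \|W_kg_k\|_2^2 - \|W_{k-1}g_k\|_2^2 \big) \notag \\
& \leq \sum_{k \geq 0} \big( \|W_kg_k\|_2^2 - \|W_{k-1}g_{k-1}\|_2^2 \big) \lesssim 1. \label{heat} \end{align}
The quantity $\sup_{CQ}|P_kg_k - c_Q(v)|$ is at most
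\[ \sup_{CQ} |2^{-k}\nabla P_kg_k| + \sup_{CQ} |P_kg_k - \eta_k * R_kg_k|. \]
The Fourier transforms of both functions here are supported in $2^kB$, and are $O(|2^{-k}\xi||\widehat{g_k}(\xi)|)$. For the second function, this is because $\hat\eta(0) = s(0) = 1$. Now apply \eqref{bern}, \eqref{sample} and \eqref{heat}. \end{proof}

\begin{lemma}\label{convex} There are seminorms $N_Q$ such that
\[ \sum_{k \geq 0} \sum_{Q \in \calD_k} \|c_Q - N_Q\|_{L^2(B)}^2 |Q| \lesssim 1. \]
\end{lemma}

\begin{proof} Fix $Q \in \calD_k$. For $m > k$, let $a_m(v) := (\eta_k * g_m^v)(x_Q)$, so that $0 \leq a_m(v) \leq |v|$. Since $P_mg_m = S_mG_m$, one has $\eta_k * g_m = S_m(\eta_k * G_m)$. The function $\eta_k * G_m$ is $O(2^k)$-Lipschitz, so it differs from $\eta_k * g_m$ by $O(2^{k-m})$. Convolving \eqref{recursion} with $\eta_k$ then gives
\begin{equation}\label{ca} |c_Q(v) - a_m(v)| \lesssim 2^{k-m} + (w_k * E^v_{k,m})(x_Q), \qquad v \in B. \end{equation}

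Fix an integer $J \geq 1$, put $m := k + 4J$, and define
\[ N(v) := \inf \Big\{ \sum_i |t_i|\big(a_m(v_i) + 2^{-J}\big) : v = \sum_i t_iv_i, \ t_i \in \R, \ v_i \in B \Big\}, \]
where the sums are finite. This is a seminorm with $N(v) \leq 2|v|$. I claim that
\begin{equation}\label{sandwich} a_{m-J}(v) - O(2^{-J}) \leq N(v) \leq a_m(v) + 2^{-J}, \qquad v \in B. \end{equation}
The upper bound is clear. For the lower bound, choose a representation of $v$ whose cost is at most $N(v) + 2^{-J} \leq 3$. One may assume that it has at most $n+1$ terms, by Carath\'eodory's theorem for the cone in $\R^{n+1}$ generated by the vectors $(\sgn(t_i)v_i, a_m(v_i) + 2^{-J})$. The bound on the cost forces $\sum |t_i| \leq 3 \cdot 2^J$.

Travel from $0$ to $2^{J-m}v$ by taking, for each $i$, $\lfloor 2^J|t_i| \rfloor$ steps equal to $\sgn(t_i)2^{-m}v_i$, followed by one final step of length at most $(n+1)2^{-m}$. A step of type $i$ has endpoints $\{b, b + 2^{-m}v_i\}$ for some $|b| \leq 3 \cdot 2^{2J-m}$. Since $2^k|b| \leq 3 \cdot 2^{-2J}$,
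\begin{align*} \int \rho(x+b, x+b+2^{-m}v_i)\eta_k(x_Q - x) \, dx & = 2^{-m}(\eta_k * g_m^{v_i})(x_Q + b) \\
& \leq 2^{-m}\big(a_m(v_i) + O(2^{-2J})\big). \end{align*}
Estimate $\rho(x, x + 2^{J-m}v)$ by the triangle inequality along this path, translated by $x$. Integrating against $2^{m-J}\eta_k(x_Q - x) \geq 0$ gives
\[ a_{m-J}(v) \leq \sum_i |t_i|\big(a_m(v_i) + O(2^{-2J})\big) + (n+1)2^{-J} \leq N(v) + O(2^{-J}), \]
which proves \eqref{sandwich}.

Now let $N_Q$ minimise $\|c_Q - N\|_{L^1(B)}$ over the compact family of seminorms $N \leq 2|\cdot|$, and let $\tau(Q) \lesssim 1$ be the minimum. By \eqref{ca} and \eqref{sandwich}, there is a constant $K \geq \sup_Q \tau(Q)$ such that, for all $J \geq 1$,
\[ \tau(Q) \leq K\big(2^{-J} + e_J(Q)\big), \qquad e_J(Q) := \int_B \big(w_k * (E^v_{k,k+3J} + E^v_{k,k+4J})\big)(x_Q) \, dv. \]
By \eqref{sample} and \eqref{excess}, the sum of $e_J(Q)|Q|$ over the cubes of all generations is $\lesssim J$. So, by Chebyshev's inequality, the cubes with $\tau(Q) > 2K2^{-J}$ have total volume $\lesssim J2^J$. Consequently
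\begin{equation}\label{tau} \sum_{k \geq 0}\sum_{Q \in \calD_k} \tau(Q)^{1 + 1/(n+1)}|Q| \lesssim \sum_{J \geq 1} J2^{-J/(n+1)} \lesssim 1. \end{equation}
The functions $c_Q - N_Q$ are uniformly bounded and uniformly Lipschitz on $B$, so $\|c_Q - N_Q\|_{L^\infty(B)}^{n+1} \lesssim \tau(Q)$. Hence $\|c_Q - N_Q\|_{L^2(B)}^2 \lesssim \tau(Q)^{1+1/(n+1)}$, and \eqref{tau} completes the proof. \end{proof}

\subsection{Proof of the main theorem}
For a family of functions $F = (F^v)_{v \in B}$, write
\[ \|F\|_Q := \left( \fint_{CQ} \left( \int_B |F^v(x)|^q \, dv \right)^{p/q} dx \right)^{1/p}. \]
If $Q \in \calD_k$ and $x,y \in CQ$, then $y = x + 2^{-k}v$ for some $v \in B$. This change of variables shows that $\md_{p,q}(CQ) \lesssim \|g_k - N_Q\|_Q$. Decompose
\[ g_k^v - N_Q(v) = \sum_{j \geq 0} \Delta_{k+j}g_k^v + \big[P_kg_k^v - c_Q(v)\big] + \big[c_Q(v) - N_Q(v)\big], \]
where the series converges uniformly. Since $q \leq 2$, the two brackets are controlled by Lemmas \ref{low} and \ref{convex}. By Minkowski's inequality, it remains to find $\epsilon > 0$ such that
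\begin{equation}\label{goal} \sum_{k \geq 0}\sum_{Q \in \calD_k} \|\Delta_{k+j}g_k\|_Q^2|Q| \lesssim 2^{-\epsilon j}, \qquad j \geq 0. \end{equation}

\subsubsection{The quadratic case}
If $p = q = 2$, then \eqref{goal} follows from Proposition \ref{high}, because $|u| \leq M_ku$ and the cubes $CQ$, $Q \in \calD_k$, have bounded overlap. This proves case (b).

\subsubsection{The full range of exponents}
In case (a), the supremum in $M_k$ is needed. It is used through the following lemma, which does not involve $f$.

\begin{lemma}\label{xray} Let $p$ be admissible and $q = 1$. There is $\gamma = \gamma(n,p) < \tfrac12$ with the following property. If $k,j \geq 0$, and each $F^v \in L^2$ has Fourier support in $2^{k+j+1}B$, then
\[ \sum_{Q \in \calD_k} \|F\|_Q^2|Q| \lesssim 2^{2\gamma j} \int_B \|M_k^vF^v\|_2^2 \, dv. \]
\end{lemma}

\begin{proof} Dilate by $2^k$. Then $M_k$ becomes $M_0$, and the cubes $CQ$ become a boundedly overlapping family of cubes of diameter $1$. Write
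\[ H(x) := \int_B |F^v(x)| \, dv, \qquad \Phi^v := M_0^vF^v, \qquad \Sigma := \int_B \|\Phi^v\|_2^2 \, dv. \]
Note that
\begin{equation}\label{slide} |F^v(x)| \leq \Phi^v(x - tv), \qquad 0 \leq t \leq 1. \end{equation}

I start with an $L^\infty$ bound. By \eqref{bern} and \eqref{slide}, $|F^v|^2 \lesssim \omega^v * (\Phi^v)^2$, where
\[ \omega^v(z) := \int_0^1 w_j(z - tv) \, dt \lesssim \frac{2^{j(n-1)}}{2^{-j} + |v|} \, w_0(z). \]
For $|z| \leq 2$, the last inequality holds because $w_j \leq 2^{jn}$, and the integral of $w_j$ over any line is $\lesssim 2^{j(n-1)}$. For $|z| > 2$, it holds because $w_j(z - tv) \lesssim w_0(z)$. Since $\int_B (2^{-j} + |v|)^{-1} \, dv \lesssim j+1$, Cauchy--Schwarz in $v$ gives
\[ H^2 \lesssim (j+1)2^{j(n-1)} \int_B w_0 * (\Phi^v)^2 \, dv. \]
As in \eqref{sample}, it follows that
\begin{equation}\label{Hinfty} \sum_Q \|H\|^2_{L^\infty(CQ)} \lesssim (j+1)2^{j(n-1)}\Sigma. \end{equation}
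This proves the lemma for $n = 1$.

Let $n \geq 2$ and $2 \leq r < 2n/(n-1)$. The next step is the standard $L^2$ estimate for the X-ray transform. Let $u \geq 0$ be supported in $CQ$, with $\|u\|_{r'} = 1$. Then
\begin{align*} \int_B \|S_0^vu\|_2^2 \, dv & \leq \int u(x) \int_{-1}^1\int_B u(x + tv) \, dv \, dt \, dx \\
& \lesssim \int \int_B \frac{u(x)u(x+z)}{|z|^{n-1}} \, dz \, dx \lesssim 1, \end{align*}
by Young's inequality, since $|z|^{1-n} \in L^{r/2}(B)$. The functions $S_0^vu$ are supported in $B(x_Q,2)$, so \eqref{slide} implies
\[ \int uH \leq \int_B \int (S_0^vu)\Phi^v \, dx \, dv \lesssim \left( \int_B \int_{B(x_Q,2)} (\Phi^v)^2 \, dx \, dv \right)^{1/2}. \]
By duality and bounded overlap,
\begin{equation}\label{Hr} \sum_Q \|H\|_{L^r(CQ)}^2 \lesssim \Sigma. \end{equation}

One may assume that $p \geq 2n/(n-1)$. With $\vartheta := 1 - r/p$, H\"older's inequality, \eqref{Hinfty} and \eqref{Hr} give
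\[ \sum_Q \|H\|^2_{L^p(CQ)} \leq \sum_Q \|H\|_{L^r(CQ)}^{2(1-\vartheta)}\|H\|_{L^\infty(CQ)}^{2\vartheta} \lesssim \big[(j+1)2^{j(n-1)}\big]^{\vartheta}\Sigma. \]
Admissibility of $p$ means precisely that $1 - 2n/((n-1)p) < 1/(n-1)$. So $(n-1)\vartheta < 1$ if $r$ is close enough to $2n/(n-1)$, and any $\gamma$ with $(n-1)\vartheta < 2\gamma < 1$ will do. \end{proof}

Now choose $\sigma \in (\gamma,\tfrac12)$. Lemma \ref{xray} and Proposition \ref{high} give \eqref{goal} with $\epsilon = 2(\sigma - \gamma)$. This concludes the proof of Theorem \ref{main}. \qed

\subsection{Consequences and examples}
The normalisations made above are no longer in force.

\begin{remark}\label{minimiser} A seminorm dominates a linear functional with the same Lipschitz constant. Hence any seminorm which does at least as well as $N = 0$ in the definition of $\md_{2,2}(Q)$ is $O(L)$-Lipschitz. In particular the infimum is attained, and for a minimiser $N$ the function $|d(f(x),f(y)) - N(x-y)|$ is $O(L)$-Lipschitz on $Q \times Q \subset \R^{2n}$. Integrating its square near a maximum point, one finds that
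\[ \md_{\infty,\infty}(Q)^{2n+2} \lesssim L^{2n}\md_{2,2}(Q)^2. \]
\end{remark}

Combined with Theorem \ref{main}(b), this gives the following strengthening of \cite{AS}.

\begin{cor}\label{sup} If $f \colon \R^n \to X$ is $L$-Lipschitz, then for every $C \geq 1$,
\[ \sum_{Q \in \calD,\, Q \subset Q_0} \md_{\infty,\infty}(CQ)^{2n+2}|Q| \lesssim_{n,C} L^{2n+2}|Q_0|, \qquad Q_0 \in \calD. \]
\end{cor}

The next proposition shows that Theorem \ref{main}(a) contains \eqref{classical}.

\begin{proposition}\label{scalar} Let $f \colon \R^n \to \R$ be $1$-Lipschitz, and let $F(x) := f(x) + 2x_1$. Then $\beta_p(Q) \lesssim \md_{p,1}(C_nQ)$ for all cubes $Q$ and all $1 \leq p \leq \infty$, where $\beta_p$ refers to $f$, $\md_{p,1}$ refers to $F$, and $C_n$ depends only on $n$. \end{proposition}

\begin{proof} Assume that $\diam(Q) = 1$, and choose $C_n$ so that $C_nQ \supset B(x_Q,20)$. Given a seminorm $N$, let $e(x,v) := F(x+v) - F(x) - N(v)$. For $v \in B(10e_1,2)$ one has $F(x+v) > F(x)$, so $e(x,v)$ is the error appearing in $\md_{p,1}$. Let $\psi_1$ and $\psi_2$ be smooth probability densities supported in $B$ and $B(10e_1,1)$, respectively, and put
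\[ \tilde F(x) := \int (\psi_1 * \psi_2)(v)\big[F(x+v) - N(v)\big] \, dv. \]
Since derivatives of $\psi_1$ and $\psi_2$ have integral zero,
\begin{align*} \tilde F(x) - F(x) & = \int (\psi_1 * \psi_2)(v)e(x,v) \, dv, \\
\partial_i\partial_j \tilde F(x) & = \iint \partial_i\psi_1(a)\partial_j\psi_2(v)e(x+a,v) \, dv \, da. \end{align*}
So $\|\tilde F - F\|_{L^p(Q)}$ and $\|\nabla^2\tilde F\|_{L^\infty(Q)}$ are both bounded by a constant times the quantity minimised in $\md_{p,1}(C_nQ)$. Approximate $F$ by the first order Taylor polynomial of $\tilde F$ at $x_Q$, and recall that $F - f$ is linear. \end{proof}

\begin{ex}\label{endpoint} This standard construction shows that \eqref{classical}, and hence Theorem \ref{main}(a), fails for $n \geq 2$ and $p = 2n/(n-2) \in (2,\infty]$. Let $\theta$ be a small negative power of $2$, and let $c = c(n) > 0$ be small. For $1 \leq t \leq c\theta^{-n}$, place the tent $(\theta\ell - |x - x_Q|)_+$ in each dyadic cube $Q \subset [0,1)^n$ of side $\ell = \theta^{2t}$. Let $f$ be the maximum of all the tents.

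For each $t$, at least half of these cubes $Q$ avoid the larger tents, and there $f$ differs from the tent of $Q$ by at most $\theta^3\ell$. Let $R \subset Q$ be a dyadic cube with a corner at $x_Q$ and side at least $2\theta\ell$. Integrating only over the cube of side $2\theta\ell$ in that corner gives $\beta_p(R)^2|R| \gtrsim \theta^n|Q|$, since $1 + n/p = n/2$. There are $\sim \log(1/\theta)$ such cubes $R$. So the sum in \eqref{classical} is $\gtrsim \log(1/\theta)$, although $f$ is $1$-Lipschitz. \end{ex}

\begin{ex}\label{diagonal} Let $n \geq 3$ and $p > 2(n-1)/(n-2)$. I show that Theorem \ref{main} fails for $\md_{p,p}$. Take $\theta$ and $c$ as above. Choose a set $\mathcal E$ of $\sim \theta^{1-n}$ unit vectors whose spans make angles at least $5\theta$ with each other. To the pairs $(i,e)$ with $1 \leq i \leq \theta^{-2}$ and $e \in \mathcal E$, assign disjoint sets $\mathcal L_{i,e} \subset \{\theta^3,\theta^6,\ldots\}$ of $\lfloor c\theta^{1-n} \rfloor$ side lengths, so that a larger $i$ always receives smaller lengths. For a cube $Q$ of side $\ell$, define the thin tent
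\[ b_{Q,e}(x) := \big( \theta^2\ell/10 - \theta^2|(x - x_Q) \cdot e| - \theta|\pi_e(x - x_Q)| \big)_+, \]
where $\pi_e$ is the orthogonal projection to $e^\perp$. It is supported in $B(x_Q,\ell/10)$. Let $b_{i,e}$ be the maximum of the $b_{Q,e}$ over the dyadic cubes $Q \subset [0,1)^n$ with side in $\mathcal L_{i,e}$. Put
\[ \lambda_i := 1 + 2i\theta^2 \quad \text{and} \quad u_{i,e}(x) := \lambda_i \, e \cdot x + b_{i,e}(x). \]
If $v$ makes the angle $\alpha \in [0,\pi/2]$ with the span of $e$, then
\[ |u_{i,e}(x+v) - u_{i,e}(x)| \leq (\lambda_i - \alpha^2/3 + \theta^2 + \theta\alpha)|v|. \]
This is always at most $\lambda_{i+1}|v|$, and it is at most $\lambda_i|v|$ if $\alpha \geq 4\theta$. Define
\[ \rho_i(x,y) := \max\Big\{ \lambda_i|x-y|, \ \max_{e \in \mathcal E}|u_{i,e}(x) - u_{i,e}(y)| \Big\}, \qquad \rho := \max_i \min\{\rho_i,s_i\}, \]
where $s_i$ is $4\sqrt n$ times the largest length assigned to $i$. Then $\rho$ is a metric, and the identity $f \colon \R^n \to (\R^n,\rho)$ is $4$-Lipschitz.

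Fix $\ell \in \mathcal L_{i,e}$. Each larger length in $\mathcal L_{i,e}$ produces tents which meet a proportion $\lesssim \theta^{n-1}$ of the cubes of side $\ell$. So at least half of these cubes $Q$ meet no such tent, and then $0 \leq b_{i,e} - b_{Q,e} \leq \theta^5\ell$ on $Q$. Also $\rho(x,y) = \rho_i(x,y)$ for $x,y \in Q$ with $|x-y| \geq \ell/4$. Indeed $\rho_i(x,y) \leq s_i$, while $\rho_{i'} \leq \rho_i$ for $i' < i$, and $s_{i'} \leq \ell/4$ for $i' > i$.

Let $b_{Q,e}(y) \geq \theta^2\ell/20$. Let $\ell/4 \leq |v| \leq \ell/3$, and let the angle between $v$ and $e$ be at most $\theta/10$. The points $y \pm v$ lie in $Q$, outside the support of $b_{Q,e}$. Therefore
\[ \rho(y,y+v) = \lambda_i|v|, \qquad \rho(y-v,y) \geq u_{i,e}(y) - u_{i,e}(y-v) \geq \lambda_i|v| + \theta^2\ell/30. \]
A seminorm assigns the same value to these two pairs. Both $y$ and $v$ range over sets of measure $\sim \theta^{n-1}|Q|$, so $\md_{p,p}(Q) \gtrsim \theta^{2 + 2(n-1)/p}$. There are $\sim \theta^{-2n}$ side lengths in total. Hence the sum of $\md_{p,p}(Q)^2|Q|$ is $\gtrsim \theta^{4 + 4(n-1)/p - 2n}$, which tends to infinity as $\theta \to 0$. \end{ex}

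\section{Proofs in metric spaces}\label{metricSection}

\subsection{Uniform rectifiability and flatness coefficients}
Let $(X,d)$ be a complete metric space, and let $\mu := \mathcal H^n$. Assume that $X$ is \emph{Ahlfors $n$-regular}, that is, $\mu(B(x,r)) \sim r^n$ for $x \in X$ and $0 < r < \diam(X)$. The space $X$ is \emph{uniformly rectifiable} if each such ball contains a set of measure $\gtrsim r^n$ which is an $O(1)$-Lipschitz image of a subset of $B(0,r) \subset \R^n$. Two results from the literature will be used.
\begin{itemize}
\item[(S)] Schul \cite[Corollary 1.2]{Sc}: if $X$ is uniformly rectifiable, then the maps in the definition can be taken $L$-bi-Lipschitz for a fixed $L \geq 1$.
\item[(B)] Bate, Hyde and Schul \cite[Theorem A]{BHS}: $X$ is uniformly rectifiable if it satisfies the \emph{bilateral weak geometric lemma}. This means the following. For $\epsilon > 0$, consider the pairs $(x,t)$ such that $B(x,t)$ is not within Gromov--Hausdorff distance $\epsilon t$ of a ball of radius $t$ in an $n$-dimensional normed space. Then, for every $\epsilon$, the restriction of $d\mu \, dt/t$ to these pairs is a Carleson measure.
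\end{itemize}

Fix a system $\calQ$ of Christ--David cubes \cite{Ch}. It consists of nested Borel partitions $\calQ_j$ of $X$, for $2^{-j} \leq \diam(X)$. Each $Q \in \calQ_j$ contains a ball $B(x_Q,c_02^{-j})$ and has diameter at most $c_0^{-1}2^{-j}$, where $0 < c_0 \leq \tfrac12$ is fixed. Write $r_Q := 2c_0^{-1}2^{-j}$ and $B_Q := B(x_Q,r_Q)$. The notation $Q \subset Q_0$ means that $Q$ is $Q_0$ or one of its descendants.

\begin{definition} For $\Lambda \geq 1$ and $Q \in \calQ$, define $b\iota_\Lambda(Q) \geq 0$ by
\begin{align*} b\iota_\Lambda(Q)^2 := \inf_{N,h} \frac{1}{r_Q^2} \bigg[ & \fint_{3B_Q}\fint_{3B_Q} |d(x,y) - N(h(x) - h(y))|^2 \, d\mu(x) \, d\mu(y) \\
& + \fint_{B_N(h(x_Q),r_Q)} \dist_N(z,h(2B_Q))^2 \, dz \bigg]. \end{align*}
Here $N$ ranges over the norms on $\R^n$, $h$ ranges over the $\Lambda$-Lipschitz maps $3B_Q \to (\R^n,N)$, and $B_N$ and $\dist_N$ refer to the norm $N$.
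\end{definition}

The first term measures how far $h$ is from an isometry, and it is modelled on the number $\iota_{2,n}$ of \cite{FV}. The second term measures the holes in the image of $h$. Constant maps show that $b\iota_\Lambda(Q) \lesssim 1$.

\begin{thm}\label{UR} A complete Ahlfors $n$-regular metric space $X$ is uniformly rectifiable if and only if, for some $\Lambda \geq 1$,
\begin{equation}\label{GL} \sum_{Q \subset Q_0} b\iota_\Lambda(Q)^2\mu(Q) \lesssim \mu(Q_0), \qquad Q_0 \in \calQ. \end{equation}
\end{thm}

\begin{remark} The new content is the ``only if'' part. It shows in particular that uniformly rectifiable metric spaces satisfy the geometric lemma $\mathrm{GLem}(\iota_{2,n},2)$ of \cite{FV}. The ``if'' part is a short deduction from (B), and it would work with any positive power in place of $2$. For $n = 1$, a characterisation by unilateral coefficients is given in \cite{FV}. No unilateral characterisation is claimed here. \end{remark}

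\subsection{Proof of the square function characterisation}
The following fact is used repeatedly. If an $O(1)$-Lipschitz function has $L^2$ average at most $\epsilon r$ over a cube or a norm ball of size $r$, then it is $o(1)r$ there. Here $o(1)$ tends to zero with $\epsilon$, uniformly. By Ahlfors regularity, the same conclusion holds on $2B_Q$ if the average is taken over $3B_Q$, and similarly for products of these balls.

\begin{proof}[Proof of the ``only if'' part] The argument follows the big pieces scheme of David and Semmes \cite[Part IV]{DS}. Fix $Q_0 \in \calQ$. By (S), there are a compact set $A \subset Q_0$ with $\mu(A) \gtrsim \mu(Q_0)$, and an $L$-bi-Lipschitz bijection $h \colon A \to A' \subset \R^n$. Embed $X$ isometrically in $\ell^\infty$. Extending each coordinate, one obtains an $O(1)$-Lipschitz extension $h \colon X \to \R^n$, and an $L$-Lipschitz extension $f \colon \R^n \to \ell^\infty$ of $(h|_A)^{-1}$. Write $\rho(z,z') := \|f(z) - f(z')\|_\infty$ and $\delta(x) := \dist(x,A)$. Since $f \circ h$ is the identity on $A$,
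\begin{equation}\label{compare} |d(x,y) - \rho(h(x),h(y))| \lesssim \delta(x) + \delta(y), \qquad x,y \in X. \end{equation}

Let $\mathcal F$ be the family of cubes $Q \subset Q_0$ which meet $A$. For $Q \in \mathcal F \cap \calQ_j$, choose $Q' \in \calD$ of side $2^{-j}$ which meets $h(Q \cap A)$. The map $Q \mapsto Q'$ is boundedly many to one, and all the cubes $Q'$ lie in boundedly many dyadic cubes of volume $\sim \mu(Q_0)$. Fix $C \lesssim 1$ so large that $CQ'$ always contains $h(3B_Q)$ and $B(h(x_Q),4Lr_Q)$. With $\md_{2,2}$ referring to $f$, put
\[ \epsilon(Q)^2 := \md_{2,2}(CQ')^2 + \frac{1}{r_Q^2}\fint_{3B_Q} \delta^2 \, d\mu + \frac{1}{r_Q^2}\fint_{CQ'} \dist(z,A')^2 \, dz. \]
Then
\begin{equation}\label{epsSum} \sum_{Q \in \mathcal F} \epsilon(Q)^2\mu(Q) \lesssim \mu(Q_0). \end{equation}
For the first term, this is Theorem \ref{main}(b). For the second, note that a point $x$ lies in $3B_Q$ for boundedly many $Q \in \mathcal F$ of each generation, and only if $x \in 4B_{Q_0}$ and $r_Q \gtrsim \delta(x)$. The sum of $(\delta(x)/r_Q)^2$ over these cubes is therefore bounded. The third term is treated in the same way.

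I claim that, for a suitable $\Lambda \lesssim 1$,
\begin{equation}\label{pointwise} b\iota_\Lambda(Q) \lesssim \epsilon(Q), \qquad Q \in \mathcal F. \end{equation}
One may assume that $\epsilon(Q)$ is small. Write $r := r_Q$, let $N$ be a minimiser for $\md_{2,2}(CQ')$, and let $\phi(z,z') := |\rho(z,z') - N(z - z')|$. By Remark \ref{minimiser}, $\phi$ is $O(1)$-Lipschitz. Hence $\phi$ is $o(1)r$ on $CQ' \times CQ'$, the function $\dist(\cdot,A')$ is $o(1)r$ on $CQ'$, and $\delta(x_Q) = o(1)r$. Since $f$ is $L$-bi-Lipschitz on $A'$, it follows that
\[ |z|/(2L) \leq N(z) \leq 2L|z|, \]
first for $|z| = r$, and then for all $z$. So $N$ is a norm, $h$ is $\Lambda$-Lipschitz into $(\R^n,N)$ for some $\Lambda \lesssim 1$, and $B_N(h(x_Q),2r) \subset CQ'$. I test $b\iota_\Lambda(Q)$ with this pair $N,h$.

Let $z \in B_N(h(x_Q),r)$, and let $h(a)$, $a \in A$, be a point of $A'$ nearest to $z$. Then $h(a) \in CQ'$, and \eqref{compare} gives
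\[ d(a,x_Q) \leq N(h(a) - h(x_Q)) + o(1)r < 2r. \]
So $\dist_N(z,h(2B_Q)) \lesssim \dist(z,A')$, which takes care of the second term in $b\iota_\Lambda(Q)$.

For the first term, by \eqref{compare}, it suffices to show that
\begin{equation}\label{transfer} \iint_{3B_Q \times 3B_Q} \big[ \phi(h(x),h(y))^2 - (\delta(x) + \delta(y))^2 \big]_+ \, d\mu \, d\mu \lesssim \iint_{CQ' \times CQ'} \phi^2. \end{equation}
For $\lambda > 0$, let $Y_\lambda$ be the set of pairs in $3B_Q \times 3B_Q$ with
\[ \delta(x) + \delta(y) \leq \lambda < \phi(h(x),h(y)). \]
This set is empty unless $\lambda \lesssim r$. Divide $CQ'$ into congruent cubes of side $\sim \lambda$, so small that $\phi$ varies by less than $\lambda/2$ on the product of any two of them. For each such cube $R$, the set $\{x : h(x) \in R, \ \delta(x) \leq \lambda\}$ has diameter $\lesssim \lambda$ by \eqref{compare}, and hence measure $\lesssim |R|$. Summing over the products which meet $\{\phi > \lambda\}$, one gets
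\[ (\mu \times \mu)(Y_\lambda) \lesssim |\{(z,z') \in CQ' \times CQ' : \phi(z,z') > \lambda/2\}|. \]
Integration against $2\lambda \, d\lambda$ gives \eqref{transfer}, and thus \eqref{pointwise}.

By \eqref{epsSum}, \eqref{pointwise} and Chebyshev's inequality, there are constants $M,c > 0$, independent of $Q_0$, such that
\begin{equation}\label{bigSet} \mu\Big( \Big\{ x \in Q_0 : \sum_{x \in Q \subset Q_0} b\iota_\Lambda(Q)^2 \leq M \Big\} \Big) \geq c\mu(Q_0). \end{equation}
The usual John--Nirenberg argument finishes the proof. Let $\alpha(Q)$ equal $b\iota_\Lambda(Q)^2$ on an arbitrary finite family of cubes, and zero elsewhere. Let
\[ K := \sup_{Q_0 \in \calQ} \frac{1}{\mu(Q_0)} \sum_{Q \subset Q_0} \alpha(Q)\mu(Q) < \infty. \]
Given $Q_0$, consider the maximal cubes $R \subset Q_0$ with $\sum_{R \subset Q \subset Q_0} \alpha(Q) > M$. By \eqref{bigSet}, their total measure is at most $(1-c)\mu(Q_0)$. The cubes contained in none of them contribute at most $M\mu(Q_0)$ to the sum. Hence $K \leq M + (1-c)K$, so $K \leq M/c$, and \eqref{GL} follows. \end{proof}

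\begin{proof}[Proof of the ``if'' part] Suppose that $b\iota_\Lambda(Q)$ is small. Write $r := r_Q$, and take nearly optimal $N$ and $h$. Then
\[ |d(x,y) - N(h(x) - h(y))| \leq \kappa r, \qquad x,y \in 2B_Q, \]
and every point of $B_N(h(x_Q),r)$ lies within $N$-distance $\kappa r$ of $h(2B_Q)$, where $\kappa = o(1)$.

Let $x \in Q$ and $r/4 \leq t \leq r/2$. The map $h$ sends $B(x,t)$ into $B_N(h(x),t + \kappa r)$, and it distorts distances by at most $\kappa r$. If $z \in B_N(h(x),t - 3\kappa r)$, then $z \in B_N(h(x_Q),r)$. So $N(z - h(y)) \leq \kappa r$ for some $y \in 2B_Q$, and necessarily $d(x,y) < t$. Therefore $B(x,t)$ lies within Gromov--Hausdorff distance $O(\kappa)t$ of $B_N(h(x),t)$, with the centres corresponding.

Consequently, for each $\epsilon > 0$ there is $\epsilon' > 0$ such that the exceptional pairs in (B) are covered by the sets $Q \times [r_Q/4,r_Q/2]$ with $b\iota_\Lambda(Q) > \epsilon'$. By \eqref{GL} and Chebyshev's inequality, these cubes satisfy a Carleson packing condition. So $X$ satisfies the bilateral weak geometric lemma, and it is uniformly rectifiable by (B). \end{proof}

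\end{document}
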